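\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,{#1})}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}

\begin{document}
\title[Large values in the prime geodesic theorem]{On large values of the error term in the prime geodesic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The error term $E(x)$ in the prime geodesic theorem for the modular surface is conjectured to be $O(x^{1/2+\varepsilon})$, while the classical $\Omega$-result of Hejhal exceeds $\sqrt x$ only by a factor $\sqrt{\log\log x}$. We prove unconditionally that $E(x)=\Omega_\pm\big(\sqrt x(\log x)^{1-\varepsilon}\big)$ for every $\varepsilon>0$, and that such values occur in $[T,2T]$ for all large $T$. We also give a lower bound of Gaussian shape for the measure of the set on which $|E(x)|$ is large. A probabilistic model suggests that the exponent $1$ of the logarithm is best possible.
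\end{abstract}

\maketitle

\section{Introduction and statement of results}

Since the work of Selberg it has been known that the closed geodesics on a hyperbolic surface of finite area are distributed much like the prime numbers, with the eigenvalues of the Laplacian in the role of the zeros of the Riemann zeta function. The most studied example is the modular surface, where counting geodesics amounts to counting classes of indefinite binary quadratic forms. Let $P$ run over the hyperbolic conjugacy classes of $\mathrm{PSL}_2(\Z)$, let $N(P)$ be the norm of $P$, and let $P_0$ be the primitive class of which $P$ is a power. We write
$$
\Psi(x)=\sum_{N(P)\le x}\log N(P_0)=x+E(x).
$$
The prime geodesic theorem states that $E(x)=o(x)$. The trace formula gives $E(x)\ll x^{3/4+\varepsilon}$, and the exponent was lowered by Iwaniec \cite{iw}, by Luo and Sarnak \cite{ls}, and by Soundararajan and Young \cite{sy}, among others. It is conjectured that $E(x)\ll x^{1/2+\varepsilon}$.\\

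Much less is known about large values. Hejhal \cite{hej1,hej2} showed that
\begin{equation}\label{hejhal}
E(x)=\Omega_\pm\big(\sqrt{x\log_2x}\big),
\end{equation}
where $\log_2x=\log\log x$. This is the counterpart of Littlewood's theorem on primes. The iterated logarithm reflects the fact that the terms of the spectral expansion of $E(x)$ oscillate in the variable $\log x$, so that very few of them can be brought into phase. The individual jumps of $\Psi$ are governed by values $L(1,\chi)$, and should not exceed $\sqrt x\log_2x$ in order of magnitude. To our knowledge, no $\Omega$-result gaining a power of $\log x$ has been obtained for the modular surface. We show that every power below the first is attained, with either sign and in every dyadic interval.

\begin{thm}\label{th1}
Let $\varepsilon>0$. For all sufficiently large $T$ there are $x_+,x_-\in[T,2T]$ such that
$$
E(x_+)\ge\sqrt{x_+}\,(\log x_+)^{1-\varepsilon}\qquad\text{and}\qquad E(x_-)\le-\sqrt{x_-}\,(\log x_-)^{1-\varepsilon}.
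$$
\end{thm}

\begin{thm}\label{th2}
Let $\varepsilon>0$. There is a constant $C(\varepsilon)$ such that for all sufficiently large $T$, and all $V$ with $\sqrt{\log T\log_2T}\le V\le(\log T)^{1-\varepsilon}$, we have
$$
\operatorname{meas}\big\{x\in[T,2T]:\ |E(x)|\ge V\sqrt x\big\}\ge T\exp\left(-C(\varepsilon)\frac{V^2}{\log T}\right).
$$
\end{thm}

These results should be compared with the following heuristic, which is not used in the proofs. In the explicit formula for $E(x)/\sqrt x$, the eigenvalue $1/4+t_j^2$ contributes a wave of amplitude about $1/t_j$, and the relevant range is $t_j\le\sqrt x$. By Weyl's law the squares of these amplitudes have a sum of order $\log x$. One may therefore expect $E(x)/\sqrt x$ to behave on $[T,2T]$ like a Gaussian variable with variance of order $\log T$. This agrees with Theorem \ref{th2} up to the constant. Since $[T,2T]$ contains about $\sqrt T$ distinct norms, the model predicts a maximum of order $\log T$. If so, Theorem \ref{th1} is optimal apart from the $\varepsilon$.\\

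We work with class numbers rather than with eigenvalues. The suitably weighted number of classes of trace $n$ is a limit periodic function of $n$ whose Fourier coefficients are Kloosterman sums; see Bogomolny, Leyvraz and Schmit \cite{bls} and Peter \cite{pe}. From this expansion we show that each of $\gg\log x$ dyadic scales contributes an oscillation of size $\gg\sqrt x$ to $E(x)$. This requires a lower bound of the expected order for the mean square of Kloosterman sums over the modulus. We obtain it by inserting a small cofactor into the argument with three prime factors due to Michel \cite{mi} and Fouvry and Michel \cite{fm}.

The contributions of the different scales then have to be given a common sign. As in the resonance method \cite{so}, we bound a maximum from below by an average against a non-negative weight. Our weight is a Riesz product of Haar functions, of the kind used by Hal\'asz \cite{ha} in discrepancy theory, with one factor for each scale. It is far too long to be expanded, and it is concentrated on a thin set on which the oscillations might conceivably vanish. We exclude this by repeated use of the Cauchy--Schwarz inequality over longer and longer ranges of scales. Only moments of bounded order are needed for this, but they are needed with a power saving. They come from counting linear relations between fractions, in the spirit of Montgomery and Vaughan \cite{mv} and Montgomery and Soundararajan \cite{ms}.\\

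Some questions remain open. The order of the moments that we use grows as $\varepsilon\to0$, and we do not obtain $E(x)=\Omega(\sqrt x\log x)$. In Theorem \ref{th2} we cannot prescribe the sign, since we have no control over the distribution of $E(x)$ at the coarsest scales. Finally, the argument is arithmetic, and gives no improvement of \eqref{hejhal} for non-arithmetic surfaces.

\section{Proof of Theorem \ref{th1}}\label{sec:th1}

We may assume that $\varepsilon<1/2$. Let $T$ be large, and set $X=\sqrt T$, $\LL=\log X$ and
$$
\nu=\lceil3/\varepsilon\rceil,\qquad k=2^{\nu+1},\qquad J=\lfloor\LL/(20k)\rfloor,\qquad U=2^J,\qquad Q=U^4.
$$
Thus $U$ exceeds a fixed power of $X$, and $Q\le X^{1/(5k)}$. Implied constants may depend on $\varepsilon$. We write $e(t)=e^{2\pi it}$, $\tau$ for the divisor function, and $\|t\|$ for the distance from $t$ to $\Z$. The Kloosterman sums
$$
S(h,h';r)=\sideset{}{^*}\sum_{z\mods r}e\Big(\frac{hz+h'\bar z}{r}\Big)
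$$
are real, and by Weil's bound $|S(h,h;r)|\le\tau(r)\sqrt r$ when $(h,r)=1$. For this bound, the large sieve and the Bombieri--Vinogradov theorem we refer to \cite{ik}.\\

Let $\delta=Df^2$ be a positive non-square discriminant, with $D$ fundamental. Let $\rho_c(\delta)$ be the number of $b\mods{2c}$ with $b^2\equiv\delta\mods{4c}$, and put
$$
L(s,\delta)=\frac{\zeta(2s)}{\zeta(s)}\sum_{c\ge1}\frac{\rho_c(\delta)}{c^s}=\sum_{q\ge1}\frac{\lambda_q(\delta)}{q^s}.
$$
By \cite[Proposition 3]{za},
\begin{equation}\label{zagier}
L(s,\delta)=L(s,\chi_D)\sum_{dl\mid f}\mu(d)\chi_D(d)\,d^{-s}\,l^{1-2s}.
\end{equation}
A hyperbolic class of trace $n\ge3$ has norm $N_n=\big((n+\sqrt{n^2-4})/2\big)^2$. With $a(n)=L(1,n^2-4)$, the formula of Kuznetsov and Bykovskii (see \cite[Proposition 2.2]{sy}) states that
$$
\Psi(x)=2\sum_{n\ge3,\ N_n\le x}\sqrt{n^2-4}\;a(n).
$$
For integers $X<n\le3X$ we set $F(n)=\big(\Psi(N_n)-n(n+1)\big)/X$. Then
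\begin{equation}\label{EF}
E(x)=XF(n)+O(X)\qquad(N_n\le x<N_{n+1}),
\end{equation}
and
\begin{equation}\label{incr}
F(n)-F(n-1)=\frac{2\sqrt{n^2-4}\,a(n)-2n}{X}.
\end{equation}

We first approximate $a(n)$ by a short trigonometric polynomial. By \eqref{zagier} we have $a(n)\ll X^{o(1)}$. Burgess's bound $\sum_{m\le t}\chi_D(m)\ll t^{1/2}D^{3/16+o(1)}$ from \cite{bu}, together with \eqref{zagier}, gives $\sum_{q\le t}\lambda_q(\delta)\ll t^{1/2}\delta^{3/16+o(1)}$. So with $Z=X^{7/8}$, partial summation yields
\begin{equation}\label{burgess}
a(n)=\sum_{q\le Z}\frac{\lambda_q(n^2-4)}{q}+O\big(X^{-1/16+o(1)}\big).
\end{equation}
The substitution $b=2z-n$ shows that $\rho_c(n^2-4)$ is the number of units $z\mods c$ with $z+\bar z\equiv n\mods c$. Detecting this congruence by additive characters, we find that
$$
\rho_c(n^2-4)=\sum_{r\mid c}\frac{\phi(c)}{c\,\phi(r)}\,C_r(n),\qquad C_r(n)=\sideset{}{^*}\sum_{h\mods r}S(h,h;r)\,e\Big(\frac{hn}{r}\Big).
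$$
A comparison of Euler factors gives
$$
\sum_{c\equiv0\mods r}\frac{\phi(c)}{\phi(r)\,c^{1+s}}=\frac{\zeta(s)}{r^{1+s}}\prod_{p\nmid r}\big(1-p^{-1-s}\big).
$$
Hence we have the identity of Dirichlet series
$$
L(s,n^2-4)=\zeta(2s)\sum_{r\ge1}\frac{C_r(n)}{r^{1+s}}\sum_{(b,r)=1}\frac{\mu(b)}{b^{1+s}}.
$$
The sum in \eqref{burgess} therefore equals $\sum_{r\le Z}w_rr^{-2}C_r(n)$, where
$$
w_r=\sum_{\substack{l^2b\le Z/r\\(b,r)=1}}\frac{\mu(b)}{l^2b^2}=\prod_{p\mid r}\big(1-p^{-2}\big)^{-1}+O\big(\sqrt{r/Z}\big).
$$
In particular $w_r\ll1$, and $w_r\ge1/2$ for $r\le Q$. By the large sieve and Weil's bound, the part of this sum with $R<r\le2R$ has mean square $\ll X^{o(1)}(1/R+R/X)$ over $X<n\le3X$. Setting $A(n)=\sum_{2\le r\le Q}w_rr^{-2}C_r(n)$, we conclude that
\begin{equation}\label{approx}
\frac1X\sum_{X<n\le3X}|a(n)-1-A(n)|^2\ll\frac{X^{o(1)}}{Q}.
\end{equation}

For $1\le j\le J$ and $H=2^j$ we consider the Haar coefficient
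$$
\Delta_j(y)=\frac1H\sum_{0\le v<H/2}\big(F(y+H/2+v)-F(y+v)\big)
$$
and its model
$$
f_j(y)=\frac1H\sum_{0\le v,v'<H/2}A(y+1+v+v').
$$
Let $\eta_j(y)=|\Delta_j(y)-(2y/X)f_j(y)|$. For $X<y\le2X$ and $y<n\le y+H$, the right-hand side of \eqref{incr} is $(2y/X)(a(n)-1)+O(HX^{-1+o(1)})$. So \eqref{approx} and Minkowski's inequality give
\begin{equation}\label{eta}
\frac1X\sum_{X<y\le2X}\eta_j(y)^2\ll X^{o(1)}\Big(\frac{H^2}{Q}+\frac{H^4}{X^2}\Big)\ll\frac1U.
\end{equation}

Let $\mathcal F$ be the set of reduced fractions $\xi=h/r\in(-1/2,1/2]$ with $2\le r\le Q$. The function $f_j$ is real, and $f_j(y)=\sum_{\xi\in\mathcal F}\widehat f_j(\xi)e(\xi y)$ with
\begin{equation}\label{coef}
|\widehat f_j(\xi)|=\frac{w_r|S(h,h;r)|}{r^2H}\left(\frac{\sin(\pi H\xi/2)}{\sin\pi\xi}\right)^2\ll B(\xi):=\frac{\tau(r)}{|h|\sqrt r}\min\Big(H|\xi|,\frac1{H|\xi|}\Big).
\end{equation}
We write $\langle G\rangle$ for the mean value of a periodic function $G$ on $\Z$, and $\sigma_j^2=\langle f_j^2\rangle$. Then
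\begin{equation}\label{B2}
\sigma_j^2\ll\sum_{\xi\in\mathcal F}B(\xi)^2\ll\LL^4.
\end{equation}
A lower bound is provided by the next lemma, which is proved in Section \ref{sec:kl}.

\begin{lemma}\label{kl}
For all sufficiently large $H$ we have $\displaystyle\sum_{H<r\le8H}\frac{S(1,1;r)^2}{r^2}\gg1$.
\end{lemma}

Until the end of the proof of Lemma \ref{res} we assume that $J/4\le j\le J/2$, so that $Q\le H^{16}$. All estimates are uniform in this range. For $\xi=1/r$ with $H<r\le8H$, the quotient of sines in \eqref{coef} is at least $H/\pi$. Thus Lemma \ref{kl} gives $\sigma_j\ge\sigma_0$ for an absolute constant $\sigma_0>0$. We put $g=f_j/\sigma_j$, so that $\langle g^2\rangle=1$ and $\widehat g(\xi)\ll B(\xi)$.

Call a tuple $(\xi_1,\dots,\xi_m)$ \emph{paired} if its indices can be split into pairs $\{i,l\}$ with $\xi_i+\xi_l=0$.

\begin{lemma}\label{pair}
Let $m$ be fixed. The sum of $B(\xi_1)\cdots B(\xi_m)$ over all tuples in $\mathcal F^m$ which satisfy $\xi_1+\dots+\xi_m\in\Z$ and are not paired is $\ll_mH^{-1/(25m)}$.
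\end{lemma}

\begin{proof}
We have $B(h/r)\le H^{o(1)}|h|^{-1}r^{-1/2}\min(1,r/H)$. At the cost of a factor $H^{o(1)}$ we may therefore fix the numerators $h_i$ and the integer $\sum\xi_i$. It remains to sum $\prod_ir_i^{-1/2}\min(1,r_i/H)$ over the possible denominators.

Since the fractions are reduced, a prime dividing one $r_i$ divides at least two of them. For $i\ne l$, let $d_{il}=d_{li}$ be the product of the primes $p$ which divide $r_i$ and $r_l$ and satisfy $p^2\,\|\,r_1\cdots r_m$. Then $r_i=s_i\prod_{l\ne i}d_{il}$, where $s=s_1\cdots s_m$ is cube-full, and
$$
\prod_ir_i^{-1/2}=s^{-1/2}\prod_{i<l}d_{il}^{-1}.
$$
There are $O(t^{1/3})$ cube-full numbers up to $t$. So this expression, summed freely over all $s_i,d_{il}\le Q$ with $s$ cube-full, gives at most $H^{o(1)}$. For the same reason the terms with $s>H^{1/4}$ contribute at most $H^{-1/24+o(1)}$. The terms with some $r_i\le H^{1/2}$ contribute at most $H^{-1/2+o(1)}$.

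In each remaining tuple, every $i$ has a partner $l$ with $d_{il}\ge H^{1/(4m)}$. Suppose that $\xi_i+\xi_l\ne0$ for one such pair. The relation then has the form $\alpha/d_{il}=\alpha'$, where $\alpha\ne0$ and $\alpha'$ depend only on the other variables. Hence $d_{il}$ is determined by these variables, and such tuples contribute at most $H^{-1/(4m)+o(1)}$. Otherwise, for every $i$ there is an $l$ with $\xi_l=-\xi_i$. No denominator $r$ occurs three times, since then $r^3$ would divide $s$. So the tuple is paired.
\end{proof}

As a first consequence, $\langle g^4\rangle\le3+o(1)$. Since $t^2-t^4/6\le|t|$ for all real $t$, the function $G_0=g^2-g^4/6$ satisfies
\begin{equation}\label{G0}
G_0\le|g|,\qquad\langle G_0\rangle\ge2/5.
\end{equation}

Call a function on $\Z$ \emph{admissible} if it is a real linear combination of products of at most $k$ translates of $g$, the empty product included, and the absolute values of the coefficients have sum at most $\LL^{O(1)}$.

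\begin{lemma}\label{mix}
Let $G$ be admissible. Then $|\langle G\rangle|\le\LL^{O(1)}$, and
\begin{equation}\label{transfer}
\frac1X\sum_{X<y\le2X}G(y)=\langle G\rangle+O(X^{-1/2}).
\end{equation}
If $M,R$ are positive integers with $MR\le H$, and $G^*(y)=\frac1R\sum_{0\le v<R}G(y+vMH)$, then
\begin{equation}\label{var}
\big\langle(G^*-\langle G\rangle)^2\big\rangle\le\LL^{O(1)}\big(R^{-1/8}+H^{-1/(50k)}\big).
\end{equation}
\end{lemma}

\begin{proof}
The Fourier coefficients of $G$ satisfy $|\widehat G|\le\LL^{O(1)}\sum_{0\le m\le k}B^{*m}$, where $B^{*m}$ is the $m$-fold convolution modulo $1$. The first claim thus follows from Lemma \ref{pair} and \eqref{B2}. Moreover $\sum_\theta|\widehat G(\theta)|\le\LL^{O(1)}Q^k$, and every non-zero frequency has $\|\theta\|\ge Q^{-k}$. As $Q^{2k}\le X^{2/5}$, summing geometric series gives \eqref{transfer}.

Let $\Theta(t)=|R^{-1}\sum_{0\le v<R}e(vt)|^2$, so that $\Theta(t)\le\min(1,(R\|t\|)^{-2})$. By Parseval's identity, to prove \eqref{var} it suffices to estimate
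$$
\sum_{\theta\not\equiv0\mods1}B^{*m}(\theta)^2\,\Theta(MH\theta)\qquad(1\le m\le k).
$$
Since $B$ is even, this is a sum over tuples $(\xi_1,\dots,\xi_{2m})$ with integral sum, for which $\theta=\xi_1+\dots+\xi_m$ is not an integer. By Lemma \ref{pair} the tuples which are not paired contribute $O(H^{-1/(50k)})$. In a paired tuple some pair has exactly one index $\le m$, because $\theta\ne0$. We sum over this pair first and use \eqref{B2} for the others. It is thus enough to show that, uniformly for real $\alpha$,
\begin{equation}\label{equi}
\sum_{\xi\in\mathcal F}B(\xi)^2\,\Theta(MH\xi+\alpha)\le\LL^{O(1)}R^{-1/8}.
\end{equation}
By the Cauchy--Schwarz inequality and the bound $\sum_{r\le Q}\tau(r)^4/r\ll\LL^{16}$, the square of the left-hand side is
$$
\ll\LL^{16}\sum_{h\ne0}\frac1{h^2}\sum_{r\le Q}\frac1r\min\Big(\frac{H|h|}{r},\frac r{H|h|}\Big)\,\Theta\Big(\frac{MHh}{r}+\alpha\Big).
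$$
Fix $h$ and a dyadic range $Y<r\le2Y$, and put $t=H|h|/Y$. We claim that this range contributes $O(R^{-1/4})$ to the inner sum. This is clear unless $R^{-1/4}\le t\le R^{1/4}$. In that case $Y\ge HR^{-1/4}$, and the argument of $\Theta$ is monotone in $r$ with derivative of order $Mt/Y$. The number of $r$ for which it lies within $R^{-1/2}$ of an integer is
$$
\ll(Mt+1)\Big(\frac{YR^{-1/2}}{Mt}+1\Big)\ll YR^{-1/4}+MR^{1/4}\ll YR^{-1/4},
$$
where we used $MR\le H$. For all other $r$ we have $\Theta\le1/R$. This proves the claim, and hence \eqref{equi}.
\end{proof}

We now construct the weight. Let $y$ and $u$ be independent and uniformly distributed on the integers in $(1.1X,1.3X]$ and $[0,U)$, respectively, and let $n=y+u$. For $0\le i\le J$ put $n_i=y+2^i\lfloor u/2^i\rfloor$, and let $\E_i$ denote conditional expectation given $y$ and $n_i$. Thus $\E_J$ is the average over $u$ with $y$ fixed, and we write $\overline F(y)=\E_JF(n)$. Each $n_i$ lies in $(X,2X]$ and takes any given value with probability $O(1/X)$.

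For $1\le i\le J$ let $\omega_i=-1$ or $+1$ according as $n$ lies in the left or the right half of $[n_i,n_i+2^i)$. Then $\E_i\omega_i=0$ and $\E_{i-1}F(n)-\E_iF(n)=\omega_i\Delta_i(n_i)$, so that
\begin{equation}\label{haar}
F(n)=\overline F(y)+\sum_{i=1}^J\omega_i\Delta_i(n_i).
\end{equation}
Let $0<\beta\le\LL^{-2/\nu}$, fix one of the signs $\pm$, and define
$$
W_i=\prod_{i<l\le J}\big(1\pm\beta\,\omega_l\operatorname{sgn}\Delta_l(n_l)\big),\qquad W=W_0,
$$
with the convention $\operatorname{sgn}0=1$. The weight $W_i$ is positive and depends only on $y$ and $n_i$. We have $\E_iW=W_i$, and hence $\E_JW_i=1$. Also
\begin{equation}\label{ratio}
(1-\beta)^{l-i}\,W_l\le W_i\le e^{\beta(l-i)}\,W_l\qquad(i\le l\le J).
\end{equation}
Since $\E_i\big[W\omega_i\Delta_i(n_i)\big]=\pm\beta W_i|\Delta_i(n_i)|$, it follows from \eqref{haar} that
\begin{equation}\label{gain}
\pm\E_J\big[W\,(F(n)-\overline F(y))\big]=\beta\sum_{i=1}^J\E_J\big[W_i\,|\Delta_i(n_i)|\big].
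\end{equation}
All terms on the right are non-negative, so we may discard those with $i\notin[J/4,J/2]$.

\begin{lemma}\label{res}
Let $c_1=\sigma_0/20$. For all but $o(X)$ integers $y\in(1.1X,1.3X]$ we have, for both choices of the sign,
$$
\pm\E_J\big[W\,(F(n)-\overline F(y))\big]\ge c_1\beta J.
$$
The bound $o(X)$ is uniform in $0<\beta\le\LL^{-2/\nu}$.
\end{lemma}

\begin{proof}
Fix the sign, and fix $j\in[J/4,J/2]$. Let $\ell_0=0$, and $\ell_t=\lfloor\LL^{t/\nu}\rfloor$ for $1\le t\le\nu-1$. Put $j_t=j+\ell_t$. Since $\ell_t=o(J)$, we have $j_t\le J$ and $2^{\ell_t}\le H$. Starting from $G_0$, we define for $1\le t\le\nu-1$
$$
G^*_{t-1}(z)=2^{\ell_{t-1}-\ell_t}\sum_{0\le v<2^{\ell_t-\ell_{t-1}}}G_{t-1}\big(z+v2^{j_{t-1}}\big),\qquad G_t=\big(G^*_{t-1}-\langle G_{t-1}\rangle\big)^2.
$$
The purpose of this definition is that
\begin{equation}\label{cond}
\big|\E_{j_t}G_{t-1}(n_{j_{t-1}})-\langle G_{t-1}\rangle\big|=G_t(n_{j_t})^{1/2}.
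\end{equation}
The function $G_t$ involves products of at most $2^{t+2}\le k$ translates of $g$. By induction and the first claim of Lemma \ref{mix}, it is admissible. We apply \eqref{var} with $M=2^{\ell_{t-1}}$ and $R=2^{\ell_t-\ell_{t-1}}$. As $\ell_{t-1}+\log\LL=o(\ell_t)$ and $\ell_t=o(\log H)$, this gives
\begin{equation}\label{small}
\langle G_t\rangle\le e^{-\ell_t/20}\qquad(1\le t\le\nu-1).
\end{equation}

We claim that nearly the same bound holds in the presence of the weight, namely
\begin{equation}\label{claim}
z_t:=\E\big[W_{j_t}G_t(n_{j_t})\big]\le e^{-\ell_t/30}\qquad(1\le t\le\nu-1).
\end{equation}
For $t=\nu-1$ we use $W_{j_t}\le e^{\beta J}$, $G_t\ge0$ and \eqref{transfer} to get $z_t\ll e^{\beta J}(\langle G_t\rangle+X^{-1/2})$. This suffices, because $\beta J=o(\ell_{\nu-1})$. Now let $1\le t<\nu-1$, and assume \eqref{claim} for $t+1$. By \eqref{ratio}, \eqref{cond} and the Cauchy--Schwarz inequality,
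\begin{align*}
z_t&\le e^{\beta\ell_{t+1}}\,\E\big[W_{j_{t+1}}G_t(n_{j_t})\big]\\
&\le e^{\beta\ell_{t+1}}\,\E\big[W_{j_{t+1}}\big(\langle G_t\rangle+G_{t+1}(n_{j_{t+1}})^{1/2}\big)\big]\\
&\le e^{\beta\ell_{t+1}}\big(\langle G_t\rangle+z_{t+1}^{1/2}\big).
\end{align*}
Here $\beta\ell_{t+1}=o(\ell_t)$ and $z_{t+1}^{1/2}\le e^{-\ell_{t+1}/60}\le e^{-\ell_t/20}$. Together with \eqref{small}, this proves \eqref{claim}.

Since $n_j\ge X$, it follows from \eqref{G0} that $|\Delta_j(n_j)|\ge2\sigma_0G_0(n_j)-\eta_j(n_j)$. Since $\beta\ell_1=o(1)$, we have $W_j\ge W_{j_1}/2$ by \eqref{ratio}. Using \eqref{cond} with $t=1$, we obtain
$$
\E_J\big[W_j|\Delta_j(n_j)|\big]\ge\tfrac12\,\E_J\big[W_{j_1}|\Delta_j(n_j)|\big]\ge\tfrac25\sigma_0-\mathcal R_j(y),
$$
where
$$
\mathcal R_j(y)=\sigma_0\,\E_J\big[W_{j_1}G_1(n_{j_1})^{1/2}\big]+e^{\beta J}\,\E_J\eta_j(n_j)\ge0.
$$
By \eqref{claim} and \eqref{eta}, we have $\E\mathcal R_j(y)\ll z_1^{1/2}+e^{\beta J}2^{-J/2}=o(1)$. So by Markov's inequality, $\sum_{J/4\le j\le J/2}\mathcal R_j(y)\le\sigma_0J/30$ for all but $o(X)$ values of $y$. The lemma now follows from \eqref{gain}.
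\end{proof}

To obtain both signs we need to know that $\overline F$ is small on average. This is a standard consequence of the trace formula.

\begin{lemma}\label{smooth}
Let $\Phi$ be a smooth function supported in $[1,2]$. Then $\int E(t^2)\Phi(t/X)\,dt\ll X^2$, where the constant depends only on bounds for $\Phi$ and its first three derivatives.
\end{lemma}

\begin{proof}
Let $Y\ge2$, and let $\psi$ be smooth, supported in $[1,4]$, and bounded together with its first three derivatives. We apply the Selberg trace formula for $\mathrm{PSL}_2(\Z)$ \cite[Chapter 11]{hej2} to the pair
$$
\gamma(v)=2\sinh(|v|/2)\,\psi(e^{|v|}/Y),\qquad\widehat\gamma(t)=\int\gamma(v)e^{itv}\,dv.
$$
For real $t$ we have $\widehat\gamma(t)\ll\sqrt Y(1+|t|)^{-3}$. The constant eigenfunction contributes $\widehat\gamma(i/2)=Y\int\psi+O(1)$. All other spectral parameters are real, and by Weyl's law they contribute $O(\sqrt Y)$. The identity, elliptic, parabolic and Eisenstein terms consist of multiples of $\gamma(0)=0$ and $\widehat\gamma(0)$, and of integrals of $\widehat\gamma(t)$ against functions which are $O(1+|t|)$. They also contribute $O(\sqrt Y)$. Hence
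\begin{equation}\label{trace}
\sum_P\log N(P_0)\,\psi(N(P)/Y)=\int_0^\infty\psi(x/Y)\,dx+O(\sqrt Y).
\end{equation}
With $\Phi_1(v)=\int_v^\infty\Phi$, the integral in the lemma equals
$$
X\Big(\sum_P\log N(P_0)\,\Phi_1\big(\sqrt{N(P)}/X\big)-\int_0^\infty\Phi_1(\sqrt x/X)\,dx\Big).
$$
We split $\Phi_1(\sqrt x/X)$ by a smooth dyadic partition of unity. The part supported on $x\le4$ contributes $O(1)$ to the bracket. To the other parts we apply \eqref{trace} with $Y=2^i\le4X^2$. So the bracket is $O(X)$.
\end{proof}

Fix a smooth function $\Phi\ge0$ which is supported in $[1.1,1.3]$ and is not identically zero. We have $\sqrt{N_m}=m+O(1/m)$, and $F(m)\ll X$ by the prime geodesic theorem. So \eqref{EF} and Lemma \ref{smooth} give, uniformly for $0\le u<U$,
$$
\sum_y\Phi(y/X)F(y+u)=\frac1X\int E(t^2)\,\Phi\Big(\frac{t-u}{X}\Big)\,dt+O(X)\ll X.
$$
Consequently $\sum_y\Phi(y/X)\overline F(y)\ll X$.

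Now take $\beta=\LL^{-2/\nu}$. For every $y$ we have $\max_u\pm F(y+u)\ge\pm\overline F(y)$. Since $W\ge0$ and $\E_JW=1$, Lemma \ref{res} improves this to
$$
\max_{0\le u<U}\pm F(y+u)\ge\pm\overline F(y)+c_1\beta J
$$
for all but $o(X)$ values of $y$. Averaging with the weight $\Phi(y/X)$, we find for each sign an integer $m\in(1.1X,1.3X+U]$ with
$$
\pm F(m)\ge(c_1+o(1))\beta J-O(1)\gg\LL^{1-2\varepsilon/3}.
$$
Then $N_m\in[T,2T]$, and by \eqref{EF} we may take $x_\pm=N_m$. The proof of Theorem \ref{th1} is complete.

\section{Proof of Theorem \ref{th2}}

We keep the notation of Section \ref{sec:th1}, and pass from a large weighted mean to a frequency estimate as in \cite[Section 3]{ammp}, with H\"older's inequality in place of pointwise bounds. Choose $\beta=6V/(c_1J)$. Then $\beta\ll\LL^{-\varepsilon}$, so $\beta\le\LL^{-2/\nu}$ for large $T$, and Lemma \ref{res} applies.

By the large sieve and \eqref{B2}, each $f_i$ with $1\le i\le J$ has mean square $O(\LL^4)$ on $(X,2X]$. The terms of the sum in \eqref{haar} are orthogonal, so \eqref{eta} gives
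$$
\E\,|F(n)-\overline F(y)|^2=\sum_{i=1}^J\E\,\Delta_i(n_i)^2\ll\LL^5.
$$
Hence all but $o(X)$ values of $y$ satisfy both $\E_J|F(n)-\overline F(y)|^2\le\LL^6$ and the conclusion of Lemma \ref{res}. Fix such a $y$, and choose the sign so that $\pm\overline F(y)\ge0$. Let $\mathcal U$ be the set of $u\in[0,U)$ with $\pm(F(y+u)-\overline F(y))>3V$. Then $|F(y+u)|>3V$ for $u\in\mathcal U$.

The weighted mean in Lemma \ref{res} is at least $6V$, and the complement of $\mathcal U$ contributes at most $3V$ to it. Also $\E_JW^4=(1+6\beta^2+\beta^4)^J\le e^{7\beta^2J}$. Therefore
$$
3V\le\E_J\big[W\,|F(n)-\overline F(y)|\,\mathbf 1_{\mathcal U}(u)\big]\le e^{7\beta^2J/4}\,\LL^3\,\big(|\mathcal U|/U\big)^{1/4},
$$
and so $|\mathcal U|\ge U\LL^{-12}e^{-7\beta^2J}$.

An integer has at most $U$ representations as $y+u$. Summing over $y$, we find $\gg X\LL^{-12}e^{-7\beta^2J}$ integers $m\in(1.1X,1.3X+U]$ with $|F(m)|>3V$. The corresponding intervals $[N_m,N_{m+1})$ are disjoint, lie in $[T,2T]$, and have length at least $X$. On each of them $|E(x)|\ge3VX-O(X)\ge V\sqrt x$ by \eqref{EF}. So the set in Theorem \ref{th2} has measure $\gg T\LL^{-12}e^{-7\beta^2J}$. Since $\beta^2J\ll V^2/\log T$ and $\log\LL\le V^2/\log T$, Theorem \ref{th2} follows.

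\section{Proof of Lemma \ref{kl}}\label{sec:kl}

For squarefree $r$ and $(b,r)=1$ put $K_r(b)=S(\bar b,\bar b;r)^2/r$, so that $0\le K_r(b)\le\tau(r)^2$. The twisted multiplicativity of Kloosterman sums takes the form
\begin{equation}\label{twist}
K_{rs}(b)=K_r(bs)K_s(br)\qquad\text{for }(r,s)=1.
\end{equation}
Hence the mean value $\kappa(r)$ of $K_r$ over the reduced residues is multiplicative. For an odd prime $p$, the congruence $z+\bar z\equiv z'+\bar z'\mods p$ has $2p-4$ solutions. Thus $\sum_{b\not\equiv0}S(b,b;p)^2=p^2-2p-1$, and $1-2/p\le\kappa(p)\le1$. In this section $m$ runs over the odd squarefree integers up to $H^{0.01}$. It follows that
\begin{equation}\label{kappa}
\sum_m\frac{\kappa(m)}{m}\gg\log H.
\end{equation}

By a theorem of Katz \cite{ka}, the numbers $S(1,b;p)/(2\sqrt p)$ with $1\le b<p$ become equidistributed for the Sato--Tate measure as $p\to\infty$. We have $S(\bar b,\bar b;p)=S(1,\bar b^2;p)$, and the map $b\mapsto\bar b^2$ is two-to-one. So there is a constant $c_0>0$ such that for all large $p$ the set $\mathcal B_p$ of reduced residues $b$ with $K_p(b)<c_0$ has at most $(p-1)/4$ elements.

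Let $P_1,P_2$ run over the powers of $2$ in $[H^{0.32},H^{0.34}]$, and put $P_3=H/(mP_1P_2)$. Then all three $P_i$ lie in $[H^{0.31},H^{0.36}]$. We consider the moduli $r=mp_1p_2p_3$ with distinct primes $p_i\in(P_i,2P_i]$. They lie in $(H,8H]$, and each arises at most six times. By \eqref{twist},
\begin{equation}\label{incl}
K_r(1)\ge c_0^3\,K_m(p_1p_2p_3)\Big(1-\sum_{i=1}^3\mathbf 1_{\mathcal B_{p_i}}(r/p_i)\Big).
\end{equation}

Fix $m,P_1,P_2$, and let $\Sigma$ be the sum of $K_m(p_1p_2p_3)$ over these triples of primes. We claim that for each $i$
\begin{equation}\label{bad}
\sum_{p_1,p_2,p_3}K_m(p_1p_2p_3)\,\mathbf 1_{\mathcal B_{p_i}}(r/p_i)\le\frac\Sigma4+O(m^3H^{0.87}).
\end{equation}
The three cases are alike, so take $i=1$. Write $\mathbf 1_{\mathcal B_p}=\sum_{\chi\mods p}\alpha_p(\chi)\chi$. Then $\sum_\chi|\alpha_p(\chi)|^2\le1$ and $\alpha_p(\chi_0)\le1/4$, so the principal characters contribute at most $\Sigma/4$. For the other characters we fix the class of $p_2p_3$ modulo $m$ and use $K_m\le m^2$. Their contribution is at most
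$$
m^2\sum_{v\mods m}\ \sum_{p_1}\ \sum_{\substack{\chi\mods{p_1}\\\chi\ne\chi_0}}|\alpha_{p_1}(\chi)|\,\bigg|\sum_{\substack{p_2\ne p_3\\p_2p_3\equiv v\mods m}}\chi(p_2p_3)\bigg|.
$$
By the Cauchy--Schwarz inequality and the large sieve for primitive characters, this is
$$
\ll m^3P_1^{1/2}\big((P_1^2+P_2P_3)P_2P_3\big)^{1/2}\le m^3H\Big(\frac{P_1}{P_2P_3}+\frac1{P_1}\Big)^{1/2}.
$$
Since $P_2P_3=H/(mP_1)\ge H^{0.63}$, this proves \eqref{bad}. Combining it with \eqref{incl}, we obtain
\begin{equation}\label{almost}
6\sum_{\substack{H<r\le8H\\r\text{ squarefree}}}K_r(1)\ge\frac{c_0^3}{4}\sum_{m,P_1,P_2}\Sigma-o(H).
\end{equation}

It remains to bound $\Sigma$ from below. Let $\Pi_i$ be the number of primes in $(P_i,2P_i]$, and let
$$
\mathcal D=\max_{(b,m)=1}\Big|\#\{P_3<p\le2P_3:\ p\equiv b\mods m\}-\frac{\Pi_3}{\phi(m)}\Big|.
$$
Dropping the condition that the primes be distinct changes $\Sigma$ by $O(m^2H^{0.69})$. Summing first over $p_3$, and using $K_m\ge0$ and $\kappa(m)\le1$, we get
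$$
\Sigma\ge\kappa(m)\Pi_1\Pi_2\Pi_3-mP_1P_2\mathcal D-O(m^2H^{0.69}).
$$
The second term equals $H\mathcal D/P_3$. For fixed $P_1,P_2$ and for $m$ in a dyadic range, $P_3$ varies by a factor of at most $2$, and $m\le P_3^{1/3}$. By the Bombieri--Vinogradov theorem, the sum of $\mathcal D/P_3$ over such a range is $O((\log H)^{-4})$. So the last two terms contribute $o(H)$ in total. On the other hand $\Pi_1\Pi_2\Pi_3\gg H/(m\log^3H)$, and there are $\gg\log^2H$ pairs $P_1,P_2$. By \eqref{kappa}, the right-hand side of \eqref{almost} is therefore $\gg H$. Since $S(1,1;r)^2/r^2\ge K_r(1)/(8H)$ for these $r$, the lemma follows.

\end{document}
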